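\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\dd}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbX}{{\mathbb X}}
\newcommand{\caF}{{\mathcal F}}
\newcommand{\ind}{{\mathbf 1}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Virial Expansion of Hard Spheres in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the virial series of hard spheres in dimension $d$ has radius of convergence $(1+o(1))2^{-d}$ in the packing fraction, as conjectured by Frisch and Percus. Convergence follows from an extremal principle for partition functions with complex activities, which also covers mixtures and inhomogeneous gases. Divergence is due to a singularity at negative density, which we exhibit with the help of a branching process. Consequently, in all large dimensions, the series diverges well inside the fluid phase and infinitely many virial coefficients are negative.
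\end{abstract}

\maketitle

\section{Introduction}
\label{sec intro}

The virial series expresses the pressure of a gas in powers of its density. How far it converges, and whether its divergence signals a phase transition, has been asked since the work of Mayer. For repulsive interactions it is natural to use units in which the Mayer function has integral $-1$. Lebowitz and Penrose \cite{LP} proved that the radius of convergence is then at least $0.144$. Groeneveld's criterion \cite{Gro} gives $0.231$, see \cite{RT,Jan}, and Fern\'andez and Nguyen \cite{FN} refined it using the mutual repulsion of the neighbours of a particle. Jansen, Tate, Tsagkarogiannis and Ueltschi \cite{JTTU} obtained a domain of convergence for countably many species, and Jansen, Kuna and Tsagkarogiannis \cite{JKT} for arbitrary inhomogeneous systems. All these results are sufficient conditions, and none of them locates the actual radius.

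For hard spheres, the radius of convergence heads the list of unresolved problems of Clisby and McCoy \cite{CM}. We know of no proof that it is finite in any dimension $d\geq2$. There is a precise prediction in high dimensions. Frisch and Percus \cite{FP} observed that each virial coefficient is dominated by the ring diagram as $d\to\infty$. The sum of the rings is singular at density $-1$, and this suggests that the radius tends to $1$, which corresponds to the packing fraction $2^{-d}$. The conjecture is supported by the Percus--Yevick approximation \cite{RRHS,AKV}, and it fits the negative coefficients found at low orders \cite{RH,CM}. However, the argument takes the limits in the wrong order: the radius depends on coefficients of arbitrarily high order in a fixed dimension.

In this article we prove the conjecture. The lower and upper bounds need different methods.

The first part concerns convergence, and it applies to general mixtures. We do not estimate graphs. We maximise the modulus of the partition function over all complex activity profiles, with a convex penalty for deviating from a given profile. We show that a maximiser almost solves the mean-field equation, and that this forces it to be the given profile. The partition function therefore does not vanish there. The main hypothesis is that minus the Mayer function is almost positive definite. This property was used at positive activities in \cite{KKO,GJ}. The device of extracting an equation at a touching point is borrowed from the theory of viscosity solutions.

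The second part concerns divergence. The activity expansion has a well-known singularity on the negative axis \cite{PF,BI}. In high dimensions its leading term is expected to be a square root, and a square root disappears when the density is taken as the variable. So we have to detect a correction that only affects derivatives of order about $d/2$. We start from the recursion of Michelen and Perkins \cite{MP}, a continuum analogue of Weitz's tree \cite{Wei}. At negative activity it describes a branching process with self-avoiding lineages. We compare this process with one of finite memory, and we show that the first correction is not analytic. Finite memory and the bootstrap argument come from the study of self-avoiding walks \cite{BS,Sla}. As in \cite{DP}, no lace expansion is needed.

Section \ref{sec virial} contains the results and the proof of the general convergence theorem. The branching process is introduced in Section \ref{sec trees} and the singularity is established in Section \ref{sec sing}. In Section \ref{sec spheres} we check that hard spheres satisfy the hypotheses of Section \ref{sec virial} and we complete the proofs.

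\section{General virial expansions}
\label{sec virial}

\subsection{Setting \& results}

Let $(\bbX,\dd x)$ be a measure space of finite mass $|\bbX|$. A point of $\bbX$ may encode a species as well as a position. Let $U:\bbX^2\to[0,\infty]$ be a symmetric measurable pair potential and put $K=1-\e^{-U}$. We write $K_x=K(x,\cdot)$ and $(Kf)(x)=\int K_xf$. For a complex activity $z\in L^1(\bbX)$, the partition function is
\begin{equation}
Z(z)=\sum_{n\geq0}\frac1{n!}\int_{\bbX^n}z(y_1)\cdots z(y_n)\,W(Y)\,\dd Y,\qquad W(Y)=\prod_{i<j}\bigl(1-K(y_i,y_j)\bigr),
\end{equation}
where $Y=(y_1,\dots,y_n)$. It satisfies $|Z(z)|\leq\e^{\|z\|_1}$. If $Z(z)\neq0$, the density is
\begin{equation}
\rho=z\ell,\qquad\text{where}\quad \ell(x)=\frac{Z(z-zK_x)}{Z(z)}.
\end{equation}

For hard spheres of diameter $1$, let $B$ be the open unit ball of $\bbR^d$. We always normalise the Lebesgue measure so that $B$ has volume $1$. We take for $\bbX$ a large cubic torus and $K(x,y)=\ind_B(x-y)$. For constant $z$, each Taylor coefficient of $|\bbX|^{-1}\log Z(z)$ is independent of the torus once its side is large enough. These coefficients define the pressure $p(z)$, and the virial series is defined by
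\begin{equation}
P(\rho)=\sum_{n\geq1}B_n\rho^n,\qquad P\bigl(zp'(z)\bigr)=p(z).
\end{equation}
In these units $B_1=1$, $B_2=\frac12$, and the packing fraction is $2^{-d}\rho$. Let $R_d$ be the radius of convergence of $P$.

\begin{theorem}
\label{thm main}
For hard spheres, $\lim_{d\to\infty}R_d=1$. More precisely:
\begin{itemize}
\item[(a)] For every $0<r<1$, we have $\sup_{n\geq3}|B_n|r^n\to0$ as $d\to\infty$.
\item[(b)] There are numbers $r_d\to1$ such that, for all large $d$, the function $P$ continues analytically along $(-r_d,0]$ and is singular at $-r_d$.
\end{itemize}
\end{theorem}

G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJ} have shown that there is no phase transition up to densities of order $d$. Combining the two results gives the following.

\begin{corollary}
\label{cor signs}
For all large $d$, the physical pressure is analytic at the density $R_d$. Infinitely many virial coefficients are negative, and infinitely many are positive.
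\end{corollary}

Both statements are proved in Section \ref{sec spheres}. Part (a) of the theorem is an instance of a general result, which needs the following hypothesis with a small $\eps>0$.

\begin{assumption}
\label{ass}
The kernel $K$ satisfies
\begin{itemize}
\item[(i)] $\int K_x\leq1$ and $\langle K_x,KK_x\rangle\leq\eps$ for all $x$.
\item[(ii)] $\langle f,Kf\rangle\geq-\eps\|f\|_2^2$ for all $f\in L^2(\bbX)$.
\item[(iii)] For every $x$ there is a measurable map $T:\bbX\to\bbX$ such that $\|K_{Ty}-K_y\|_1\leq\eps$ for all $y$, and the image of $K_x(y)\dd y$ under $T$ has a density bounded by $\eps$.
\end{itemize}
\end{assumption}

Condition (iii) says that the neighbourhood of a particle can be spread thinly by displacements that other particles hardly notice. If $K\leq\eps$, the identity map will do.

\begin{theorem}
\label{thm general}
For every $0<r<1$ there are $\eps_0>0$ and $C<\infty$, depending on $r$ only, such that Assumption \ref{ass} with $\eps\leq\eps_0$ implies the following.
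\begin{itemize}
\item[(a)] If $\|\nu\|_\infty\leq r$ and $z=\nu\e^{K\nu}$, then $Z(z)\neq0$ and $|\ell\,\e^{K\nu}-1|\leq C\sqrt\eps$.
\item[(b)] On the ball $\{\|\rho\|_\infty<r\}$ of $L^\infty(\bbX)$, the density-activity relation has a holomorphic inverse $z(\rho)$ with $z(0)=0$, and
\[
\Bigl|\log Z\bigl(z(\rho)\bigr)-\int\bigl(\rho+\tfrac12\rho K\rho\bigr)\Bigr|\leq C\sqrt\eps\,|\bbX|.
\]
\end{itemize}
\end{theorem}

Theorem \ref{thm general} is proved in Section \ref{sec extremal}.

\subsection{The mean-field equation}

Given $z$ with $Z(z)\neq0$, we put $F(\zeta)=Z(z+\zeta)/Z(z)$ and $g_Y=\prod_i(1-K_{y_i})$. Expanding in powers of $\zeta$ gives
\begin{equation}
\label{MM}
F(\zeta)=\sum_{n\geq0}\frac1{n!}\int_{\bbX^n}\zeta(y_1)\cdots\zeta(y_n)\,W(Y)\,F(zg_Y-z)\,\dd Y.
\end{equation}
The linear term is $\int\ell\zeta$. The next lemma shows that an upper bound on $F$ is enough for the mean-field equation to hold approximately.

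\begin{lemma}
\label{lem MF}
Let Assumption \ref{ass} hold with $\eps\leq1$. Suppose that $Z(z)\neq0$, that $\|z\|_\infty,\|\ell\|_\infty\leq A$, and that for all $\zeta\in L^2(\bbX)$,
\begin{equation}
\label{F bound}
|F(\zeta)|\leq\exp\Bigl(\Re\int\ell\zeta+A\eps^{1/4}\|\zeta\|_1+A\|\zeta\|_2^2\Bigr).
\end{equation}
Then $|\ell\,\e^{K(z\ell)}-1|\leq C\sqrt\eps$, where $C$ depends on $A$ only.
\end{lemma}

\begin{proof}
Fix $x$ and the map $T$ of (iii). Let $\zeta=-zK_x$, so that $F(\zeta)=\ell(x)$ and $\int\ell\zeta=-K(z\ell)(x)$. Let $\zeta'$ be the density of the image of $\zeta(y)\dd y$ under $T$. Then $\|\zeta'\|_1\leq A$ and $\|\zeta'\|_2^2\leq A^2\eps$. Moreover, $F(\zeta')$ is given by the right side of \eqref{MM} with $W(Y)$ and $g_Y$ replaced by $W(TY)$ and $g_{TY}$.

The functions $g_Y-1$ and $g_{TY}-g_Y$ are bounded by $1$, and their $L^1$ norms are at most $n$ and $n\eps$. By \eqref{F bound}, the entire function
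\[
\lambda\mapsto F\bigl(zg_Y-z+\lambda z(g_{TY}-g_Y)\bigr)
\]
is bounded by $C^n$ for $|\lambda|\leq\eps^{-1/2}$. By Schwarz's lemma, its values at $0$ and $1$ differ by at most $2C^n\sqrt\eps$. Next, $0\leq1-W(Y)\leq\sum_{i<j}K(y_i,y_j)$. By (i) and (iii), the integrals of $1-W(Y)$ and of $1-W(TY)$ against $\prod_iK_x(y_i)$ are at most $n^2\eps$. Summing over $n$, and also considering the term $n=1$ alone, we obtain
\begin{equation}
\label{transport}
|F(\zeta)-F(\zeta')|\leq C\sqrt\eps,\qquad\Bigl|\int\ell\zeta-\int\ell\zeta'\Bigr|\leq C\sqrt\eps.
\end{equation}

The entire function $\lambda\mapsto F(\lambda\zeta')\exp(-\lambda\int\ell\zeta')-1$ vanishes to second order at $0$. By \eqref{F bound} it is bounded by $C$ for $|\lambda|\leq\eps^{-1/4}$. Its value at $1$ is therefore $O(\sqrt\eps)$, and the lemma follows from \eqref{transport}.
\end{proof}

\subsection{Extremal activities \& absence of zeros}
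\label{sec extremal}

\begin{proof}[Proof of Theorem \ref{thm general} (a)]
We may suppose that $r\geq\frac12$. Choose $a,\delta\in(0,\frac12)$ such that
\[
r':=(r+a\e^4)\e^{2\delta}<1,
\]
and put $b=4/(\delta(1-\e^{-\delta}))$ and $\kappa=\eps^{1/4}$. Constants depend on $r$ only.

\emph{The penalty.} Define convex functions on $\bbC$ by
\[
\Gamma(m)=\tfrac a2\bigl(|m-1|-\kappa\bigr)_+^2+\tfrac b2\bigl(|m|-\e^\delta\bigr)_+^2,\qquad\psi(w)=\sup_m\bigl[\Re(mw)-\Gamma(m)\bigr].
\]
We have $-\frac12\leq\psi(w)\leq\e^\delta|w|+\frac12|w|^2$, and $\psi$ grows quadratically at infinity. The differential of $\Gamma$ is $\Re(\Gamma'(m)\,\dd m)$, where
\begin{equation}
\label{grad}
\Gamma'(m)=a\bigl(|m-1|-\kappa\bigr)_+\frac{\bar m-1}{|m-1|}+b\bigl(|m|-\e^\delta\bigr)_+\frac{\bar m}{|m|}.
\end{equation}
The first term is within $a\kappa$ of $a(\bar m-1)$, and both summands of $\Gamma$ are convex. Integration along a segment gives
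\[
\Gamma(m')-\Gamma(m)-\Re\bigl(\Gamma'(m)(m'-m)\bigr)\geq\tfrac a2\bigl(|m'-m|-2\kappa\bigr)_+^2.
\]
Hence, if $w=\Gamma'(m)$, then for all $v\in\bbC$,
\begin{equation}
\label{semiconcave}
\psi(w+v)-\psi(w)\leq\Re(mv)+2\kappa|v|+\tfrac1{2a}|v|^2.
\end{equation}

\emph{The maximiser.} Consider the functional
\[
w\mapsto\log\bigl|Z\bigl((\nu+w)\e^{K\nu}\bigr)\bigr|-\int\psi(w(x))\,\dd x
\]
on $L^2(\bbX)$. It is finite at $w=-\nu$ and it tends to $-\infty$ as $\|w\|_2\to\infty$. The function $Z$ is weakly sequentially continuous, since $W\in L^2(\bbX^n)$ and the series converges uniformly on bounded sets. The penalty is convex and continuous. So there is a maximiser $w$, and $z=(\nu+w)\e^{K\nu}$ satisfies $Z(z)\neq0$. Our goal is to show that $w=0$.

Let $F$ and $\ell$ be associated with this $z$, and put $m=\ell\,\e^{K\nu}$. Maximality means that
\begin{equation}
\label{maximal}
\bigl|F(v\e^{K\nu})\bigr|\leq\exp\int\bigl(\psi(w+v)-\psi(w)\bigr),\qquad v\in L^2(\bbX).
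\end{equation}
Replace $v$ by $\lambda v$, use convexity, and let $\lambda\downarrow0$. This gives $\Re\int mv\leq\int(\psi(w+v)-\psi(w))$ for all $v$. Thus $m(x)$ is a subgradient of $\psi$ at $w(x)$ for almost every $x$, and convex duality gives $w=\Gamma'(m)$.

Next take $v=-(\nu+w)K_x$ in \eqref{maximal}. The left side is $|\ell(x)|$. By convexity, the integrand is at most $K_x\cdot(\psi(-\nu)-\psi(w))\leq3K_x$. Hence $|\ell|\leq\e^3$ and $|m|\leq\e^4$, so $w$ and $z$ are bounded by a constant. By \eqref{semiconcave} and \eqref{maximal}, Lemma \ref{lem MF} applies, and we get
\[
m=\exp\bigl(\xi-K((\nu+w)m-\nu)\bigr)\qquad\text{with }|\xi|\leq C\sqrt\eps.
\]

\emph{Comparison with $w=0$.} The map $u\mapsto\xi-K(\nu\e^u-\nu)$ is a contraction of $\{\sup|u|\leq\delta\}$ when $\eps$ is small, because $r\e^\delta<1$. So there is a function $m_0$ with
\[
m_0=\exp\bigl(\xi-K(\nu m_0-\nu)\bigr),\qquad|m_0-1|\leq C\sqrt\eps.
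\]
For small $\eps$ we have $|m_0-1|\leq\kappa$ and $|m_0|\leq\e^{\delta/2}$. Put
\[
f=\nu(m-m_0)+wm,\qquad k=Kf.
\]
Then $m=m_0\e^{-k}$, and therefore $|m-m_0|\leq|k|\max(|m|,|m_0|)$. By \eqref{grad} we can write $f=f_1+f_2$, where
\[
|f_1|\leq(r+a\e^4)|m-m_0|,\qquad f_2=b|m|\bigl(|m|-\e^\delta\bigr)_+\leq b\e^4|m-m_0|.
\]
In particular, $|f|\leq C|k|$. Wherever $f_2>0$ we have $\Re k\leq-\delta/2$, so
\[
\Re(\bar kf)\leq(r+a\e^4)\,|k|\,|m-m_0|-\tfrac\delta2f_2.
\]
If $|m|\leq\e^{2\delta}$, the right side is at most $r'|k|^2$. If $|m|>\e^{2\delta}$, it is at most $2|k||m|-2|m|^2\leq\frac12|k|^2$, by the choice of $b$. Thus $\Re(\bar kf)\leq r'|k|^2$ in both cases.

By (i) and (ii), the spectrum of $K$ lies in $[-\eps,1]$, so $K^2\leq K+2\eps$ as operators. Hence
\[
\|k\|_2^2\leq\int\Re(\bar kf)+2\eps\|f\|_2^2\leq(r'+C\eps)\|k\|_2^2.
\]
For small $\eps$ this forces $k=0$ and $f=0$. Then $m=m_0$ and $w=\Gamma'(m_0)=0$.
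\end{proof}

\begin{proof}[Proof of Theorem \ref{thm general} (b)]
Choose $r<r_1<r_2<1$ and apply (a) with $r_2$. The density at activity $\nu\e^{K\nu}$ is $\nu+g(\nu)$, where $g$ is holomorphic and $O(\sqrt\eps)$ on the ball of radius $r_2$. By Cauchy's estimate, $g$ is $\frac12$-Lipschitz on the ball of radius $r_1$ when $\eps$ is small. The iteration $\nu\mapsto\rho-g(\nu)$, started at $0$, converges uniformly for $\|\rho\|_\infty<r$. Its limit $\nu(\rho)=\rho+O(\sqrt\eps)$ is holomorphic and provides the inverse. Finally, (a) gives
\[
\frac{\dd}{\dd\lambda}\log Z\bigl(\lambda\nu\e^{\lambda K\nu}\bigr)=\int\bigl(1+O(\sqrt\eps)\bigr)(\nu+\lambda\nu K\nu),
\]
which we integrate over $\lambda\in[0,1]$.
\end{proof}

\section{Trees with self-avoiding lineages}
\label{sec trees}

We now consider hard spheres in $\bbR^d$ at the negative activity $z=-t$, and we write $K=\ind_B$. For a bounded region $A$, let $Z(A)$ be the partition function and put $u_A(x)=tZ(A\setminus B(x,1))/Z(A)$. Differentiating $\log Z(A\setminus B(x,s))$ in $s$ and integrating over $[0,1]$, one obtains the identity of \cite{MP},
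\begin{equation}
\label{MP}
u_A(x)=t\exp\int_{A\cap B(x,1)}u_{A\setminus B(x,|y-x|)}(y)\,\dd y.
\end{equation}
Each Taylor coefficient in $t$ depends on a bounded part of $A$ only. So \eqref{MP} holds for all $A$ as an identity of formal series, and the density of the infinite system is $-u_{\bbR^d}(0)$.

A \emph{past} is a sequence $\omega=(\omega_1,\omega_2,\dots)\in B^\bbN$ of steps, the most recent one coming first. We write $\xi\omega=(\xi,\omega_1,\omega_2,\dots)$, and $0$ for the zero sequence. Given a \emph{memory} $\tau\in\{2,3,\dots,\infty\}$, let
\[
\chi_\tau(\omega)=\prod_{2\leq j\leq\tau}\ind\bigl\{|\omega_1+\dots+\omega_j|\geq|\omega_j|\bigr\},
\]
and let $u_\tau(\omega;t)$ be the unique formal power series that solves
\begin{equation}
\label{recursion}
u_\tau(\omega)=t\exp\int_Bq(\xi\omega)\,\dd\xi,\qquad q=\chi_\tau u_\tau.
\end{equation}
Apply \eqref{MP} with $x=0$ and with $A$ the complement of $\bigcup_jB(-\omega_1-\dots-\omega_j,|\omega_j|)$. This shows that \emph{the density of hard spheres at activity $-t$ is $-u_\infty(0;t)$.}

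Iteration of \eqref{recursion} expresses $u_\tau(\omega)$ as a sum over finite rooted plane trees, with an integral over a step in $B$ for each edge. A vertex $v$ has a position $x_v$, the sum of the steps leading to it. It also has a past $\omega^v$, which consists of these steps in reverse order, followed by $\omega$. If $v$ has $n_v$ children, the weight of the tree is
\begin{equation}
\label{weight}
\prod_v\frac t{n_v!}\prod_{v\neq\text{root}}\chi_\tau(\omega^v).
\end{equation}
So the coefficients of $u_\tau$ are nonnegative. They decrease with $\tau$, and they increase if a tail of $\omega$ is replaced by zeros. Let $t_\tau$ be the radius of convergence of $u_\tau(0;\cdot)$. Dropping all constraints shows that $t_\tau\geq1/\e$.

When $u_\tau(0;t)$ is finite, the weights \eqref{weight} divided by $u_\tau(\omega)$ define a probability measure $\bbP_\omega$. By \eqref{recursion}, it is the law of the branching process in which the steps from $v$ to its children form a Poisson process of intensity $q(\xi\omega^v)\dd\xi$.

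For a path $\gamma=(\xi_1,\dots,\xi_n)\in B^n$, we put
\[
X(\gamma)=\sum_{i=1}^n\xi_i,\qquad q(\gamma|\omega)=\prod_{i=1}^nq(\xi_i\cdots\xi_1\omega).
\]
Let $c_n$ be the density of $X(\gamma)$ under the measure $q(\gamma|0)\dd\gamma$, with $c_0$ the Dirac mass, and let $\bar c_n$ be its total mass. These measures are invariant under the orthogonal group. Since $q(\gamma|\omega)\leq q(\gamma|0)$, we have
\begin{equation}
\label{submult}
c_{n+m}\leq c_n*c_m.
\end{equation}
The operator $Mf(\omega)=\int_Bq(\xi\omega)f(\xi\omega)\dd\xi$ satisfies $\|M^n\|=\bar c_n$ in the supremum norm. The sum $\sum_n\bar c_n$ is the mean size of the tree under $\bbP_0$, so it is finite for $t<t_\tau$.

We also need a lower bound on $q$. Let $\omega'$ be obtained from $\omega$ by setting $\omega_j=0$ for $j>n$, and put $x_j=\omega_1+\dots+\omega_j$. A tree that is allowed for $\omega'$ but not for $\omega$ has a vertex, other than the root, within distance $1$ of some $-x_j$ with $j>n$ and $\omega_j\neq0$. A first moment bound under $\bbP_{\omega'}$ gives
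\begin{equation}
\label{influence}
\begin{split}
u_\tau(\omega)&\geq u_\tau(\omega')\Bigl(1-\sum_j\sum_{l\geq1}(c_l*K)(x_j)\Bigr),\\
q(\omega)&\geq q(\omega')\Bigl(1-\sum_j\sum_{l\geq0}(c_l*K)(x_j)\Bigr),
\end{split}
\end{equation}
where the sums run over those $j$. The term $l=0$ accounts for the factor $\chi_\tau$.

\begin{lemma}
\label{lem bootstrap}
There are an absolute constant $n_0$ and numbers $\eta=\eta(d)\to0$ such that, for all large $d$, all $\tau\leq\infty$ and all $t\leq t_\tau$,
\begin{itemize}
\item[(a)] $u_\tau(0)\leq1+\eta$, and $\bar c_n\leq1+\eta$ for all $n$;
\item[(b)] $\|c_n\|_\infty\leq n^{-2d/5}$ for all $n\geq n_0$;
\item[(c)] $0\leq\bar c_n^{\,2}-\bar c_{2n}\leq\eta$ for all $n$.
\end{itemize}
In particular, $t_\tau$ is finite.
\end{lemma}

\begin{proof}
Let $t<t_\tau$ and $S=\sup_{n\geq0}\bar c_n$. Suppose first that $S\leq2$. Then $t\leq\bar c_1\leq2$ and $u_\tau(0)=t\e^{\bar c_1}\leq15$, so $c_n\leq15^nK^{*n}$.

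The sharp Young inequality \cite{Bec,BL} states that $\|f^{*A}\|_\infty\leq(p^{A-1}/A)^{d/2}\|f\|_p^A$ for integers $A\geq2$ and $p=A/(A-1)$. As in \cite{BC}, it implies that
\[
\|f^{*A}\|_\infty\leq(\e/A)^{d/2}\|f\|_\infty\|f\|_1^{A-1}.
\]
Fix $A>\e^{10}$. For large $d$, \eqref{submult} gives $\|c_{An}\|_\infty\leq A^{-0.45d}\|c_n\|_\infty$. Hence $\|c_n\|_\infty\leq30(n/A)^{-0.45d}$ for all $n\geq1$, and (b) holds with $n_0=A^{10}$.

For fixed $n\geq2$, the number $K^{*(n+1)}(0)$ is the probability that a sum of $n$ independent uniform points of $B$ lies in $B$. It tends to $0$ as $d\to\infty$, because the squared length of the sum concentrates at $n$. We use this for the terms in which all indices are below $n_0$, and (b) for the other terms. We get
\[
\sum_{i,j\geq1}\sum_{l\geq0}(c_i*c_j*c_l*K)(0)+\sum_{l\geq1}(c_l*K*K)(0)\leq\eta_0,
\]
where $\eta_0$ depends on $d$ only and tends to $0$.

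Consider two paths $\gamma,\gamma'$ of length $n$, with $\gamma'$ following $\gamma$. Applying \eqref{influence} at each step of $\gamma'$ gives
\[
q(\gamma'|0)-q(\gamma'|\gamma)\leq q(\gamma'|0)\sum_{i,j=1}^n\sum_{l\geq0}(c_l*K)(X_i+X'_j).
\]
Here $X_i$ is the sum of the last $i$ steps of $\gamma$, and $X'_j$ is the sum of the first $j$ steps of $\gamma'$. We multiply by $q(\gamma|0)$ and integrate. The remaining steps of the two paths contribute at most $S^2$, so $\bar c_n^{\,2}-\bar c_{2n}\leq4\eta_0$. It follows that $S^2\leq S+4\eta_0$, and thus $S\leq1+4\eta_0$. The first line of \eqref{influence} with $n=0$ gives $\bar c_1\geq(1-\eta_0)u_\tau(0)$. This proves (a)--(c) with $\eta=6\eta_0$, provided that $S\leq2$.

Each $\bar c_n$ is continuous and nondecreasing in $t$, and $\bar c_n\to0$ as $n\to\infty$ when $t<t_\tau$. So $S$ is continuous on $[0,t_\tau)$. It equals $1$ at $t=0$ and it avoids the interval $(1+4\eta_0,2]$. Therefore $S\leq2$ throughout. The case $t=t_\tau$ follows by monotone convergence.
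\end{proof}

\section{The singularity at negative density}
\label{sec sing}

Put $r_d=u_\infty(0;t_\infty)$, so that $r_d\leq1+\eta$. The map $t\mapsto u_\infty(0;t)$ sends $[0,t_\infty)$ onto $[0,r_d)$ and has positive derivative. Hence $P$ continues analytically along $(-r_d,0]$.

\begin{theorem}
\label{thm sing}
For all large $d$, the point $-r_d$ is a singularity of $P$.
\end{theorem}

The proof is given at the end of this section. Here is the plan. Near its critical point, the model with memory $\tau$ is holomorphic in a parameter $s$, on a disc with radius of order $1/\tau$. We compare it with hard spheres at the much smaller scale $s\approx\tau^{-3/2}$. A finite difference of high order then removes all holomorphic terms. The contribution of one long loop survives, and it is too large to be cancelled by two loops.

From now on $d$ is large and fixed, and $\tau\to\infty$ along the powers of $2$. The constants $c,C$ and those in $O(\cdot)$ may depend on $d$ but not on $\tau$. Constants in front of powers of $\eta$ are absolute. We write $\bbD=\{s\in\bbC:|s|<c_*/\tau\}$, and we decrease $c_*>0$ finitely many times.

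\subsection{The critical point at finite memory}

Let $q$, $M$ and $c_n$ refer to $t=t_\tau$. Let $\caF$ be the space of bounded measurable functions of $(\omega_1,\dots,\omega_\tau)$, with the supremum norm. A path of length at least $\tau$ determines such a finite past. Define
\[
Qf=(M^\tau f)(0),\qquad\Delta=1\otimes Q-M^\tau,
\]
where $(g\otimes Q)f=(Qf)\,g$. The kernel of $\Delta$ is $q(\gamma|0)-q(\gamma|\omega)$, which lies between $0$ and $q(\gamma|0)$. By Lemma \ref{lem bootstrap},
\begin{equation}
\label{Delta}
\|\Delta\|\leq2,\qquad\|\Delta^2\|\leq\|Q\Delta\|=\bar c_\tau^{\,2}-\bar c_{2\tau}\leq\eta.
\end{equation}
So $J=(1+\Delta)^{-1}$ exists and $\|J\|\leq4$. Put $h=J1$ and $\pi=QJ$. We have $h(0)=1$, since $(\Delta f)(0)=0$ for all $f$. By \eqref{Delta}, we also have $\|\pi-Q\|\leq4\eta$ and $Q|h-1|\leq4\eta$.

\begin{lemma}
\label{lem fold}
We have $\bar c_n\geq1$ for all $n$, $Mh=h$, $\pi M=\pi$ and $\pi(1)=1$. Both $\pi(h)$ and $\pi(h^2)$ are $1+O(\eta)$. There are holomorphic functions $y:\bbD\to\caF$ and $\theta:\bbD\to\bbC$ with
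\[
y(s)=-sh+O(\tau|s|^2),\qquad\theta(s)=\tfrac12\pi(h^2)s^2+O(\tau|s|^3),
\]
such that, for positive $s\in\bbD$,
\[
t(s):=t_\tau\e^{-\theta(s)}<t_\tau,\qquad u_\tau(\cdot\,;t(s))=u_\tau(\cdot\,;t_\tau)\,\e^{y(s)}.
\]
\end{lemma}

\begin{proof}
With $t=t_\tau\e^{-\theta}$ and $u=u_\tau(\cdot\,;t_\tau)\e^y$, Eq.\ \eqref{recursion} reads
\begin{equation}
\label{fold}
(1-M)y+\theta=M(\e^y-1-y).
\end{equation}
The solution $y_t$ given by the sum over trees tends to $0$ in $\caF$ as $t\uparrow t_\tau$. Indeed, $u_\tau\geq t$, and $u_\tau(\omega;t_\tau)-u_\tau(\omega;t)$ is largest at $\omega=0$. If $1-M$ were invertible, the implicit function theorem would continue $u_\tau(0;\cdot)$ analytically through $t_\tau$. This would contradict Pringsheim's theorem. So $1$ is in the spectrum of $M$, and $\bar c_n=\|M^n\|\geq1$. The estimates of $\pi(h)$ and $\pi(h^2)$ follow.

If $\pi(1)\neq1$, then $1-M^\tau=1+\Delta-1\otimes Q$ has the inverse $J+h\otimes\pi/(1-\pi(1))$. This is impossible, so $\pi(1)=1$. The kernel of $1-M^\tau$ is then $\bbC h$. Its range is $\ker\pi$, since $\pi(1-M^\tau)=0$ and $(1-M^\tau)Jg=g$ for $g\in\ker\pi$. These two subspaces are complementary and invariant under $M$. On $\ker\pi$, the inverse of $1-M^\tau$ is $g\mapsto Jg-h\,\pi(Jg)/\pi(h)$. Hence $1-M$ has an inverse $G=\sum_{j<\tau}M^j(1-M^\tau)^{-1}$ on $\ker\pi$, with $\|G\|\leq C\tau$. Since $1-M$ is not invertible on $\caF$, we must have $Mh=h$, and then $\pi M=\pi$.

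Write $y=-sh+\varphi$ with $\varphi\in\ker\pi$, and put $g=\e^y-1-y$. Then \eqref{fold} is equivalent to
\[
\theta=\pi(g),\qquad\varphi=G\bigl(Mg-\pi(g)\bigr).
\]
For small $c_*$ and $s\in\bbD$, the right side of the second equation is a contraction on $\{\|\varphi\|\leq c_*/\tau\}$. Its fixed point is holomorphic in $s$, real for real $s$, and $O(\tau|s|^2)$. This defines $y(s)$ and $\theta(s)$. By uniqueness, for $t$ slightly below $t_\tau$ we have $(y_t,t)=(y(s),t(s))$ with $s$ small and real. Moreover $s>0$, because $y_t(0)<0$. The identity extends to all positive $s\in\bbD$ by analyticity.
\end{proof}

\subsection{Resolvents}

For $s\in\bbD$, put $q_s=q\,\e^{y(s)}$ and $r(s)=u_\tau(0;t_\tau)\e^{y(s)(0)}$. Let $M_s$ be the operator with weight $q_s$. For paths of length at most $4\tau$ we have
\begin{equation}
\label{qs}
q_s(\gamma|\omega)=q(\gamma|\omega)\bigl(1+O(\tau|s|)\bigr).
\end{equation}
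For $k\in\bbR^d$, define $Q_{s,k}$ and $\Delta_{s,k}$ like $Q$ and $\Delta$, with $q(\gamma|\cdot)$ replaced by $\e^{\ii k\cdot X(\gamma)}q_s(\gamma|\cdot)$. Let $|\Delta_s|$ be the operator whose kernel is the modulus of that of $\Delta_{s,k}$. By \eqref{Delta} and \eqref{qs}, we may suppose that $|\Delta_s|$ has norm at most $3$ and that its square has norm at most $\frac12$. We can then define
\[
J_{s,k}=\sum_{j\geq0}(-\Delta_{s,k})^j,\qquad\alpha(s,k)=Q_{s,k}J_{s,k}1,\qquad D=1-\alpha.
\]
As functions of $k$, these are Fourier transforms of measures in the total displacement. The measures are holomorphic in $s$ and have total variation at most $C$. The operator $1+\Delta_{s,k}-1\otimes Q_{s,k}$ is invertible if and only if $D(s,k)\neq0$, and its inverse is then
\begin{equation}
\label{rank one}
J_{s,k}+\frac{(J_{s,k}1)\otimes(Q_{s,k}J_{s,k})}{D(s,k)}.
\end{equation}
We normalise $\dd k$ so that Fourier inversion holds without constants.

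\begin{lemma}
\label{lem resolvent}
The following hold for $s\in\bbD$.
\begin{itemize}
\item[(a)] $D(s,0)=\pi(h^2)\,\tau s\,(1+O(\tau|s|))$ and $\int|\alpha(s,k)|^2\dd k\leq C$.
\item[(b)] The operator $s(1-M_s)^{-1}$ is holomorphic, has norm at most $C$, and equals $h\otimes\pi/\pi(h^2)$ at $s=0$. Moreover, $h\geq0$ and $0\leq\pi\leq Q$.
\item[(c)] $\int|x|c_n(x)\dd x\leq C\tau^{0.52}$ for $n\leq3\tau$, and
\[
c\min\bigl(1,\tau^{0.98}|k|^2\bigr)\leq D(0,k)\leq C\tau^{1.02}|k|^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $D(0,0)=1-\pi(1)=0$. The derivative of $M_s$ at $0$ is $f\mapsto-M(hf)$, so
\[
\partial_sD(0,0)=-\pi\bigl(\partial_sM_s^\tau\big|_{s=0}\,h\bigr)=\tau\pi(h^2).
\]
Since $D$ is bounded on $\bbD$, Cauchy's estimate gives the first claim. The measure with Fourier transform $\alpha$ has a density bounded by $C\|c_\tau\|_\infty\leq C$; to see this, bound the last kernel in each term of the series by $Cq(\gamma|0)$. Its $L^2$ norm is therefore bounded, and Plancherel's theorem applies.

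(b) We write $(1-M_s)^{-1}=(1-M_s^\tau)^{-1}\sum_{j<\tau}M_s^j$ and use \eqref{rank one} with $k=0$, together with (a). For $s>0$ the operator equals $s\sum_nM_s^n$, which is positive. Its limit at $0$ is positive too, so $h\geq0$ and $\pi\geq0$. Then $\pi=\pi M^\tau\leq Q$.

(c) Let $\mu_n=c_n/\bar c_n$, and let $m_2(n)$ and $m_4(n)$ be the moments of $|x|$ under $\mu_n$. We show by induction that, for $n$ a power of $2$,
\[
m_4(n)\leq4m_2(n)^2,\qquad m_2(2n)=\bigl(2+O(\sqrt\eta)\bigr)m_2(n).
\]
The first bound holds for $n=1$, since $\mu_1\leq(1+\eta)K$. Suppose that it holds for $n$. The fourth moment of $\mu_n*\mu_n$ is at most $2m_4+6m_2^2\leq14m_2^2$. The measure $(1+\eta)^2\mu_n*\mu_n-\mu_{2n}$ is nonnegative and has mass $O(\eta)$. By the Cauchy--Schwarz inequality, its second moment is $O(\sqrt\eta)m_2(n)$. This proves the relation for $m_2(2n)$. It also gives $m_4(2n)\leq14(1+\eta)^2m_2(n)^2\leq4m_2(2n)^2$.

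Consequently $\tau^{0.98}\leq m_2(\tau)\leq\tau^{1.02}$ for large $\tau$. For $n\leq3\tau$, the measure $c_n$ is dominated by a convolution of at most $2+\log_2\tau$ measures $c_{2^j}$. Each has mass at most $1+\eta$ and first moment at most $C\tau^{0.51}$. This gives the first claim.

Put $\lambda^2=|k|^2m_2(\tau)/d$. By rotation invariance, $k\cdot x$ has second moment $\lambda^2$ and fourth moment at most $12\lambda^4$ under $\mu_\tau$. Since $\alpha(0,0)=1$, we have
\[
D(0,k)=\sum_{j\geq0}(-1)^j\int(1-\cos k\cdot x)\,\nu_j(\dd x),
\]
where $\nu_j$ is the symmetric measure with Fourier transform $Q_{0,k}\Delta_{0,k}^j1$. We have $0\leq\nu_j\leq c_\tau^{*(j+1)}$, and $\nu_j$ has mass at most $2\eta^{j/2}$ by \eqref{Delta}. By the Cauchy--Schwarz inequality, the terms $j\geq1$ add up to $O(\eta^{1/4})\min(1,\lambda^2)$.

The term $j=0$ is at most $\lambda^2$. If $\lambda^2\leq\frac12$, it is at least $\frac12\lambda^2-\frac12\lambda^4\geq\frac14\lambda^2$. Suppose that $\lambda^2>\frac12$. By the Paley--Zygmund inequality, $|x|^2\geq m_2(\tau)/2$ with probability at least $\frac1{16}$. Given such a value of $|x|$, the law of $k\cdot x$ is close in total variation to a centred Gaussian of variance at least $\frac14$, because $d$ is large. So the term $j=0$ is at least $\frac1{160}$. This proves the bounds on $D(0,k)$.
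\end{proof}

\subsection{Long loops}

For positive $s\in\bbD$, let $\bbP$ be the law $\bbP_0$ with memory $\tau$ and activity $t(s)$. A \emph{collision} is a pair of vertices $(a,b)$ such that $a$ is a strict ancestor of $b$ and $|x_b-x_a|<|\xi|$, where $\xi$ is the first step from $a$ towards $b$. Under $\bbP$, the path from $a$ to $b$ has more than $\tau$ edges. By \eqref{weight},
\[
E(s):=u_\tau(0;t(s))-u_\infty(0;t(s))=r(s)\,\bbP(\text{there is a collision}).
\]
Two collisions $(a,b)$ and $(a',b')$ are \emph{near} if the tree distances from $a$ to $a'$ and from $b$ to $b'$ are both at most $\tau$. Otherwise they are \emph{far}. Let $N(a,b)\geq1$ be the number of collisions near $(a,b)$, and define
\[
\Lambda(s)=r(s)\,\bbE\sum_{\text{collisions }(a,b)}\frac1{N(a,b)},\qquad\sigma=\tau^{-3/2}.
\]

\begin{lemma}
\label{lem loops}
For $s\in[\sigma/2,2\sigma]$, we have $E(s)\leq C\tau^{5/2-2d/5}$ and
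\[
|E(s)-\Lambda(s)|\leq C\tau^{7-4d/5}.
\]
\end{lemma}

\begin{proof}
In this proof $c_n$ refers to the activity $t(s)$. By Lemmas \ref{lem resolvent} (b) and \ref{lem bootstrap} (b),
\begin{equation}
\label{sums}
\sum_{n\geq0}\bar c_n\leq C\tau^{3/2},\qquad\sum_{n\geq\tau/10}\|c_n\|_\infty\leq C\tau^{1-2d/5}.
\end{equation}
The mean number of collisions is at most the product of these sums. This proves the first bound.

If there are collisions and any two of them are near, then $\sum1/N=1$. In general, the collisions that are near all others contribute at most $1$ to this sum. Hence $\sum1/N$ differs from the indicator that there is a collision by at most the number of ordered far pairs.

Consider a far pair, with paths $\Pi$ from $a$ to $b$ and $\Pi'$ from $a'$ to $b'$. One of these paths, say $\Pi'$, has at least $\tau/2$ edges outside the other. This is clear if they share no edge. Otherwise, their symmetric difference consists of the paths from $a$ to $a'$ and from $b$ to $b'$.

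Take the subtree spanned by the root, $b$ and $b'$, and cut it at $a,a',b,b'$ and at its branch point. This yields at most five segments, in a bounded number of arrangements. By the Mecke formula, the mean number of such subtrees has density $\prod_vq_s(\omega^v)$ with respect to their steps. We bound the contribution of a segment of length $n$ by $c_n$. There is a segment of length at least $\tau/10$ in $\Pi'\setminus\Pi$, and another one in $\Pi$. We integrate over the displacement of the first subject to $x_{b'}-x_{a'}\in B$, and then over that of the second subject to $x_b-x_a\in B$. Each of these two segments contributes the second sum in \eqref{sums}, and each remaining segment contributes the first sum. The result is at most $C\tau^{13/2-4d/5}$.
\end{proof}

\begin{lemma}
\label{lem one loop}
There are functions $H(s)$ and $A(s,k)$, holomorphic in $s\in\bbD$ and bounded by $C\tau$, such that for positive $s$,
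\begin{equation}
\label{one loop}
s\Lambda(s)=H(s)+\int_{\bbR^d}\frac{A(s,k)\,\alpha(s,k)^2}{D(s,k)}\,\dd k.
\end{equation}
Moreover, $A(0,0)\geq c\tau$ and
\begin{equation}
\label{Lipschitz}
\tau^{-1}|A(s,k)-A(s,0)|+|D(s,k)-D(s,0)|\leq C\tau^{0.52}|k|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi_s$ be the complex measure defined by $\pi_s(f)=s\,r(s)\,((1-M_s)^{-1}f)(0)$. By Lemma \ref{lem resolvent} (b), it is holomorphic and has total variation at most $C$. We sum over the path from the root to $a$, and over the path $\gamma=(\xi_1,\dots,\xi_n)$ from $a$ to $b$. The Mecke formula gives
\begin{equation}
\label{spine}
s\Lambda(s)=\int\pi_s(\dd\omega)\sum_{n>\tau}\int_{B^n}q_s(\gamma|\omega)\,\phi_s\,\dd\gamma,\qquad\phi_s=\ind\{|X(\gamma)|<|\xi_1|\}\,\bbE_s\Bigl[\frac1N\Bigr].
\end{equation}
Here $\bbE_s$ averages over $\tau+1$ independent side trees, attached to $b$ and to its $\tau$ nearest ancestors. Each is a copy of the branching process with the appropriate past, stopped at generation $\tau$. These trees, the path $\gamma$, and $\omega_1,\dots,\omega_\tau$ determine $N(a,b)$.

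\emph{Continuation of $\phi_s$.} By \eqref{weight}, the law of a side tree with past $\omega'$ has the density
\[
\exp\Bigl(-n_{\rm in}\theta(s)+\sum_vy(s)(\omega^v)-y(s)(\omega')\Bigr)
\]
with respect to its law at $s=0$. The sum is over the $n_{\rm out}$ vertices of the last generation, and $n_{\rm in}$ counts the other vertices. This formula makes sense for complex $s$. Put $\beta=1/(20\tau)$. We may suppose that $|\theta|\leq\beta^2$ and $\|y\|\leq\beta$ on $\bbD$. Let $f_j(\omega')$ be the logarithm of the mean of $\exp(\beta^2n_{\rm in}+\beta n_{\rm out})$, for the process at $s=0$ stopped at generation $j$. Then $f_0=\beta$ and $f_{j+1}=\beta^2+M(\e^{f_j}-1)$. We use $\e^f-1\leq f+f^2$ for $0\leq f\leq1$, and $\|M^j\|\leq2$. By induction, for $j\leq\tau$,
\[
\|f_j\|\leq2\beta+2\tau\beta^2+2\tau(3\beta)^2=3\beta.
\]
So the complex law of each side tree has total variation at most $\e^{4\beta}$. Therefore $\phi_s$ is holomorphic on $\bbD$ and $|\phi_s|\leq\e^{4\beta(\tau+1)}\leq C$.

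\emph{The Fourier representation.} The terms $n<4\tau$ of \eqref{spine} are holomorphic and $O(\tau)$ in total, by \eqref{qs}. We include them in $H$. A longer path splits uniquely into a path $\gamma_1$ of length $2\tau$, then $j\geq0$ blocks of length $\tau$, then a path $\gamma_2$ of length $2\tau+i$ with $0\leq i<\tau$. The factor $\phi_s$ depends on the middle blocks only through $x=X(\gamma)$. We regard it as a function $\phi_s(\omega,\gamma_1,\gamma_2,x)$, which vanishes for $x\notin B$.

Fix $\omega,\gamma_1,\gamma_2$. Sum over $j$ and integrate over the middle blocks, including the factor $q_s(\gamma_2|\cdot)$. For $s>0$ this gives a finite measure in the middle displacement. Its Fourier transform is obtained by applying the operator \eqref{rank one} to $q_s(\gamma_2|\cdot)$ and evaluating at $\gamma_1$. Note that $1/D=1+Q_{s,k}\sum_j(1\otimes Q_{s,k}-\Delta_{s,k})^j1$ is bounded in $k$ for each $s>0$. We insert
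\[
\frac1D=1+\alpha+\frac{\alpha^2}D.
\]
The terms without $D$ are Fourier transforms of holomorphic measures, with total variation at most $Cq(\gamma_2|0)$. Their contribution is $O(\tau)$, and we include it in $H$. The last term is integrable in $k$ by Lemma \ref{lem resolvent} (a). Fourier inversion gives \eqref{one loop}, with
\begin{multline*}
A(s,k)=\sum_{i=0}^{\tau-1}\int\pi_s(\dd\omega)\int\dd\gamma_1\,q_s(\gamma_1|\omega)\,(J_{s,k}1)(\gamma_1)\int\dd\gamma_2\,Q_{s,k}J_{s,k}\bigl[q_s(\gamma_2|\cdot)\bigr]\\
\times\int_B\dd x\,\phi_s(\omega,\gamma_1,\gamma_2,x)\,\e^{\ii k\cdot(X(\gamma_1)+X(\gamma_2)-x)}.
\end{multline*}
By \eqref{qs}, we have $|A|\leq C\tau$. By the first moment bound in Lemma \ref{lem resolvent} (c), the operators $Q_{s,k}$, $\Delta_{s,k}$ and $J_{s,k}$ are Lipschitz in $k$ with constant $C\tau^{0.52}$. The same moment bound controls the explicit exponential, and \eqref{Lipschitz} follows.

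\emph{The lower bound.} Up to the factor $r(0)/\pi(h^2)\geq c$, each summand of $A(0,0)$ is the integral of $1/N$ against the positive measure
\[
\ind\{|x|<|\xi_1|\}\,\pi(\dd\omega)\,q(\gamma_1|\omega)h(\gamma_1)\,\pi\bigl[q(\gamma_2|\cdot)\bigr]\,\dd\gamma_1\,\dd\gamma_2\,\dd x,
\]
combined with the law of the side trees. If the indicator is replaced by $\ind_B(x)$, the mass is $\pi(h)\geq\frac12$ and $\xi_1$ has a bounded density. The ball $\{|x|<|\xi_1|\}$ has volume $|\xi_1|^d$, so the actual mass is at least $c$.

Next we bound the integral of $N$. A collision $(a',b')$ near $(a,b)$ has $a'$ on the path, at some distance $j$ above or below $a$. The vertex $b'$ lies in some generation $l$ of the side tree attached $j'$ steps above $b$. Using $\pi\leq Q$ and Lemma \ref{lem bootstrap}, we find that the integral of $N$ is at most
\[
C\sum_{j,j',l\geq0}(c_j*c_{j'}*c_l*K*K)(0)\leq C.
\]
One factor $K$ comes from the integral over $x$, and the other from the collision. By the Cauchy--Schwarz inequality, the integral of $1/N$ is at least $c$. There are $\tau$ summands, so $A(0,0)\geq c\tau$.
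\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sing}]
Put $m=4d$, and consider the finite difference
\[
\nabla f=\sum_{j=0}^m(-1)^j\binom mjf\bigl(\sigma+j\sigma/m\bigr).
\]
It equals $(\sigma/m)^m$ times an average of $f^{(m)}$ over $[\sigma,2\sigma]$. If $f$ is holomorphic in the disc $|s|<\tau^{-5/4}$, Cauchy's estimate gives
\begin{equation}
\label{difference}
|\nabla f|\leq C\tau^{-d}\sup|f|.
\end{equation}

We first show that
\begin{equation}
\label{lower}
\nabla(s\Lambda)\geq c\tau^{-0.76d}.
\end{equation}
For $|k|>\tau^{-0.6}$, Lemma \ref{lem resolvent} (c) gives $D(0,k)\geq c\tau^{-0.22}$. Also $|D(s,k)-D(0,k)|\leq C\tau^{-1/4}$ for $|s|<\tau^{-5/4}$. So this part of the integral in \eqref{one loop} is holomorphic and $O(\tau^2)$ in that disc. Together with $H$, it contributes $O(\tau^{2-d})$ to $\nabla(s\Lambda)$.

Now let $|k|\leq\tau^{-0.6}$ and $s\in[\sigma,2\sigma]$, and use the variable $w=\tau s$. By Cauchy's estimate, the $w$-derivatives of $D$ and of $A\alpha^2/A(0,0)$ up to order $m$ are bounded. By \eqref{Lipschitz} and Lemma \ref{lem resolvent}, we have
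\[
\partial_wD=\pi(h^2)+o(1),\qquad D=D(0,k)+\bigl(\pi(h^2)+o(1)\bigr)w,
\]
uniformly as $\tau\to\infty$. The function $D$ is real by symmetry, so it is positive, and it is $o(1)$. Likewise $A\alpha^2=A(0,0)(1+o(1))$. Therefore the highest power of $1/D$ dominates in the derivative:
\[
\partial_w^m\frac{A\alpha^2}D=\bigl(1+o(1)\bigr)\frac{m!\,\pi(h^2)^mA(0,0)}{D^{m+1}}.
\]
The real part is positive, so we get a lower bound by keeping only $|k|\leq\tau^{-0.76}$. There $D\leq C\tau^{-1/2}$. The step of the finite difference in $w$ is $\tau^{-1/2}/m$, and \eqref{lower} follows.

Suppose now that $-r_d$ is a regular point. Then $P$ is holomorphic near $[-r_d,0]$, and so is the activity
\[
z(\rho)=\rho\exp\int_0^\rho\frac{P'(x)-1}x\,\dd x.
\]
Thus $T(r)=-z(-r)$ is holomorphic and bounded in a neighbourhood of $[0,r_d]$ that does not depend on $\tau$. It satisfies $T(u_\infty(0;t))=t$ for $t<t_\infty$. Since $t(s)<t_\tau\leq t_\infty$, we have
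\begin{equation}
\label{T}
T\bigl(r(s)-E(s)\bigr)=t(s)
\end{equation}
for positive $s$. We know that $E(\sigma)\to0$ and that $r(s)=r(\sigma)+O(1/\tau)$ on $\bbD$. So $T(r(s))$ is holomorphic and bounded on $\bbD$ when $\tau$ is large.

As a function of $t$, the difference $E$ is a power series with nonnegative coefficients. By convexity, for $s\in[\sigma,2\sigma]$,
\[
|E'(s)|\leq|t'(s)|\,\frac{E(\sigma/2)}{t(\sigma/2)-t(s)}\leq C\tau^{4-2d/5}.
\]
Differentiating \eqref{T} gives $t'=T'(r-E)(r'-E')$. We multiply by $E$ and use Taylor's formula and Lemma \ref{lem loops} to get
\[
t'E=r'\,\bigl(T(r)-t\bigr)+O\bigl(E^2+E|E'|\bigr)=r'\,\bigl(T(r)-t\bigr)+O(\tau^{7-4d/5}).
\]
By Lemma \ref{lem fold}, the functions $r'(s)$ and $s/t'(s)$ are holomorphic and bounded on $\bbD$, after decreasing $c_*$. Hence, on $[\sigma,2\sigma]$, the function $sE(s)$ is within $O(\tau^{7-4d/5})$ of a function that is holomorphic and bounded by $C$ on $\bbD$. By Lemma \ref{lem loops}, the same is true of $s\Lambda(s)$. Then \eqref{difference} gives $|\nabla(s\Lambda)|\leq C\tau^{7-4d/5}$. Since $0.04d>7$ for large $d$, this contradicts \eqref{lower} as $\tau\to\infty$.
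\end{proof}

\section{Classical gas of hard spheres}
\label{sec spheres}

It remains to apply the theory of Section \ref{sec virial}. The geometric point is a separation of scales. The volume of a ball changes appreciably under a dilation by $1+1/d$, but the ball must be moved by about $1/\sqrt d$ before it loses an appreciable part of its overlap with itself.

\begin{lemma}
\label{lem spheres}
Hard spheres on a torus of side greater than $10$ satisfy Assumption \ref{ass} with a number $\eps=\eps(d)$ that tends to $0$ as $d\to\infty$.
\end{lemma}

\begin{proof}
We have $\int K_x=1$, and $\langle K_x,KK_x\rangle=K^{*3}(0)$ tends to $0$, as noted in the proof of Lemma \ref{lem bootstrap}. This is (i).

The eigenvalues of $K$ are of the form $\bbE\cos(k\cdot\xi)$, with $\xi$ uniform in $B$. A coordinate of $\sqrt d\,\xi$ converges in total variation to a standard Gaussian, whose characteristic function is positive. This gives (ii).

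For (iii), let $Ty=x+(1+d^{-3/4})(y-x)$ on $B(x,1)$, and $Ty=y$ elsewhere. The image of $K_x(y)\dd y$ has density at most $(1+d^{-3/4})^{-d}$, which tends to $0$. If $v_d$ denotes the usual volume of the unit ball, then
\[
\|K_{Ty}-K_y\|_1\leq2|Ty-y|\,\frac{v_{d-1}}{v_d}=O(d^{-1/4}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix $r<1$. For large $d$, Theorem \ref{thm general} (b) applies on every large torus. The iteration in its proof preserves constant functions, so a constant density corresponds to a constant activity. Hence the pressure on the torus is holomorphic for $|\rho|<r$, and it is within $C\sqrt\eps$ of $\rho+\frac12\rho^2$. Its $n$th Taylor coefficient equals $B_n$ when the torus is large enough. Cauchy's estimate gives $|B_n|\leq C\sqrt\eps\,r^{-n}$ for all $n\geq3$. This proves (a), and it shows that $\liminf R_d\geq1$.

By Theorem \ref{thm sing}, we have $R_d\leq r_d\leq1+\eta$ for large $d$. So both $R_d$ and $r_d$ tend to $1$.
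\end{proof}

\begin{proof}[Proof of Corollary \ref{cor signs}]
We use the following result of \cite[Section 1.4]{GJ}. For each $c<\log(2/\sqrt3)$ and all large $d$, the infinite-volume canonical free energy of hard spheres is analytic at packing fractions in $(0,cd\,2^{-d})$. In our units, the physical pressure is therefore analytic for $0<\rho<cd$, and this interval contains $R_d$ when $d$ is large. The physical pressure agrees with $P$ at small densities \cite{LP}, hence on all of $(0,R_d)$. So $R_d$ is a regular point of $P$. By Pringsheim's theorem, the coefficients $B_n$ cannot be eventually nonnegative, and they cannot be eventually nonpositive.
\end{proof}

We close with the limits of these results. The dimension from which they hold is very large, and we have not computed it. We have shown that $R_d$ and $r_d$ have the same limit, but not that they are equal. Accordingly, we do not claim that the signs of the $B_n$ eventually alternate.

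\end{document}
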